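# Strong uniqueness for stochastic Schrödinger equations with Borel measurable nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Zvonkin–Veretennikov theorem to dispersive equations. We prove strong existence and pathwise uniqueness for semilinear equations with additive noise whose linear part generates a unitary group with a Strichartz estimate, and whose nonlinearity contains a bounded Borel function of the solution. The noise may be smooth in space, and one complex Brownian motion is enough. The result applies to the Schrödinger equation on the circle. For a spatially localized Borel term it also applies to the mass-subcritical nonlinear Schrödinger equation on $\mathbb R^d$, $d\le3$. For $d\ge4$ we treat Hölder perturbations with exponent above $1-4/d$. The proof combines a pointwise maximal regularity estimate, a square function estimate in time, and an Osgood argument.

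## 1. Introduction

Let $(E,m)$ be a $\sigma$-finite measure space for which the real Hilbert space $H=L^2(E,m;\mathbb R^N)$, with norm $\|\cdot\|$, is separable. On an interval $[0,T]$ we study the equation
$$
du_t=\big(Au_t+F(u_t)+B(t,\cdot,u_t)\big)\,dt+dW_t,\qquad u_0\in H, \tag{1.1}
$$
where $F$ and $B$ act by pointwise composition. Our hypotheses are the following.

**(H1)** $A$ generates a strongly continuous group $S(t)$ of isometries of $H$. There are $p,r\in(2,\infty)$ and $\theta\in(0,1/2)$ such that
$$
\|S(\cdot)\varphi\|_{L^p(0,h;L^r)}\le Ch^\theta\|\varphi\|,\qquad 0<h\le1,\ \varphi\in H .
$$

**(H2)** $B:[0,T]\times E\times\mathbb R^N\to\mathbb R^N$ is measurable and bounded, and $B(t,x,z)=0$ for $x$ outside a set $O$ of finite measure.

**(H3)** One of the following holds:

- (a) $r>4$;
- (b) $r=4$ and $p\ge4$;
- (c) $r\le4$, and $B$ is Hölder continuous in $z$, uniformly in $(t,x)$, with an exponent $\alpha\in(4/r-1,1]$.

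**(H4)** $W=\sum_l\phi_l\beta^l$, where the $\beta^l$ are finitely or countably many independent real Brownian motions for a normal filtration $(\mathcal F_t)$, and $\sum_l\|\phi_l\|^2<\infty$. There are $c_0,h_*>0$ such that, for a.e. $x\in O$,
$$
\sum_l\int_{h/2}^h\big\langle (S(t)\phi_l)(x),e\big\rangle^2dt\ge c_0h|e|^2,\qquad 0<h\le h_*,\ e\in\mathbb R^N .
$$

**(H5)** $F(0)=0$ and $|F(z)-F(z')|\le C(1+|z|^\mu+|z'|^\mu)|z-z'|$ for some $\mu\ge0$. In case (c) we take $\mu=0$.

We put $Y=H\cap L^{2\mu+2}$, so that $F$ maps bounded subsets of $Y$ to bounded subsets of $H$. We also put $Z_t=\int_0^tS(t-s)\,dW_s$.

**Remark 1.1.** Hypothesis (H4) concerns the noise at one point $x$ at a time. The covariance operator of $W$ may have finite rank.

**Remark 1.2.** Without noise, both uniqueness and existence fail. Take $A=i\partial_x^2$ on the circle, $F=0$ and $u_0=0$. If $B(z)=z/|z|$ and $B(0)=0$, then $u_t=ct$ is a solution whenever $|c|=1$. If $B(z)=-1$ for $\operatorname{Re}z\ge0$ and $B(z)=1$ otherwise, then $\frac{d}{dt}\|u_t\|^2\le0$. This forces $u=0$, which is not a solution.

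**Definition 1.3.** A *solution* of (1.1) is a continuous adapted $H$-valued process $u$ such that, almost surely, $\sup_{t\le T}\|u_t\|_Y<\infty$ and
$$
u_t=S(t)u_0+\int_0^tS(t-s)\big[F(u_s)+B(s,\cdot,u_s)\big]ds+Z_t,\qquad t\le T .
$$
It is *strong* if it is adapted to the augmented filtration of $W$.

Let $B^{(k)}$ be the convolution of $B$, in the variable $z$, with a smooth probability density supported in $\{|z|\le1/k\}$.

**Theorem 1.4.** *Assume (H1)–(H5) and let $u_0\in Y$.*

*(i) Any two solutions of (1.1) on the same filtered probability space, with the same $u_0$ and $W$, are indistinguishable.*

*(ii) Suppose that the equations with $B^{(k)}$ in place of $B$ have strong solutions $u^k$, and that $\sup_t\|u^k_t\|_Y$ is bounded in probability. This is always so if $\mu=0$. Then $u^k$ converges in probability in $C([0,T];H)$ to a strong solution of (1.1).*

For the Schrödinger equation we identify $\mathbb R^2$ with $\mathbb C$ and obtain the following.

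**Theorem 1.5.** *Let $\beta$ be a complex Brownian motion and let $B$ be bounded and Borel. The equation*
$$
du=\big(i\Delta u+F(u)+B(t,x,u)\big)\,dt+\phi(x)\,d\beta \tag{1.2}
$$
*has a pathwise unique strong solution in each of the following cases.*

*(i) $E=\mathbb T$, $\phi$ is a nonzero constant, $F$ is Lipschitz with $F(0)=0$, and $u_0\in L^2$.*

*(ii) $E=\mathbb R^d$ with $d\le3$, $B$ vanishes for $x$ outside a bounded set, and $\phi$ is a Schwartz function without zeros. Either $F,u_0$ are as in (i), or $F(z)=\pm i|z|^\mu z$ with $0<\mu<4/d$ and $u_0\in H^1$.*

*(iii) $E=\mathbb R^d$ with $d\ge4$, $B,\phi$ are as in (ii), $F,u_0$ are as in (i), and $B$ is uniformly Hölder continuous in $z$ with an exponent $\alpha>1-4/d$.*

In finite dimensions, strong well-posedness for bounded Borel drift is due to Zvonkin [21] and Veretennikov [20]. Its extensions to parabolic equations use the comparison principle [16], elliptic regularity in Hilbert space [8, 9, 10], or smoothing properties of the heat semigroup [1, 2, 3].

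The closest results without parabolicity concern wave equations with Hölder drift. They are due to Masiero and Priola [19] and to Butkovsky, Gasteratos and Salins [5]. The latter paper also uses pointwise nondegeneracy of the noise, and controls the resulting products through the derivative gained by the wave propagator.

The Schrödinger group gains no derivative and is unbounded on $L^\infty$. Work on Schrödinger equations with additive noise [12], or with randomly modulated dispersion [7, 14], has centred on power nonlinearities. To our knowledge, whether additive noise restores uniqueness for Schrödinger equations with irregular nonlinearity was open even for Hölder continuous $B$.

The difficulty is as follows. Over a time $h$, the noise smooths $B$ at a point $x$ only if the drift moves $u(x)$ by less than $\sqrt h$. We control this displacement only in $L^2(E)$. The error therefore acts on the difference of two solutions as an $L^2$ potential, and for Borel $B$ every dyadic time scale contributes to it. The proof has three ingredients.

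First, we linearize along the segment joining two solutions, and control second derivatives of the smoothed drift on this segment by an almost surely finite functional. This device, based on $L^2$ maximal regularity, is due to Da Prato, Flandoli, Röckner and Veretennikov [10]. They use Girsanov's theorem, which is unavailable here because the drift is not in the range of the noise. We prove instead a pointwise estimate with exponential moments.

Second, we compare $u_s(x)$ with conditionally Gaussian variables, as in [13, 15]. We predict the drift by linear extrapolation. The prediction errors are then second differences, which are square summable over the time scales.

Third, we combine the Strichartz estimate with a martingale decomposition of stochastic sewing type [18]. If $B$ is resolved down to the time scale $2^{-n}$, errors at most double on intervals of length $c/(n\log n)$. As in Davie's argument [11], an Osgood iteration then gives uniqueness.

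We do not know whether Borel $B$ can be allowed on $\mathbb R^d$ for $d\ge4$, on tori of dimension at least two, or on $\mathbb R^d$ without localization. We do not claim that the exponent $1-4/d$ is optimal.

Section 2 contains the regularity estimates and Section 3 the linearized equation. Theorem 1.4 is proved in Section 4 from a lemma established in Section 5. Section 6 gives the applications, including Theorem 1.5.

We write $\|\cdot\|_a$ for the norm of $L^a(E)$, $|\cdot|$ for the Euclidean norm of vectors and tensors, and $\nabla$ for the derivative in $z$. Put
$$
h_j=2^{-j},\qquad q=\frac p{p-2},\qquad \rho=\frac r{r-2},
$$
and fix $j_*\ge0$ with $h_{j_*}\le h_*$. Indices $j,n$ are always at least $j_*$. Constants $C,c$ depend only on $T$, the data in (H1)–(H5), and the number $K$ introduced below. Dividing $u$ by a constant, we assume in Sections 2–5 that $|B|\le1_O$.

## 2. Regularity theory for the Gaussian averages of the drift

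### 2.1. Predictors

Fix $K\ge1$. Let $\mathcal L_K$ be the convex set of adapted processes $y:[0,T]\to H$ with deterministic $y_0$ and $K$-Lipschitz paths. We extend $y$ by constants outside $[0,T]$, and put $Z_t=0$ for $t\le0$. To $y\in\mathcal L_K$ we associate
$$
u_s=Z_s+S(s)y_s,\qquad \Theta_j(s)=S(h_j)Z_{s-h_j}+S(s)\big(2y_{s-h_j}-y_{s-2h_j}\big).
$$
For $s\ge h_j$, the predictor $\Theta_j(s)$ is $\mathcal F_{s-h_j}$-measurable, and
$$
\Theta_{j+1}=\Theta_j+\xi_j+D_j,
$$
where
$$
\xi_j(s)=\int_{s-h_j}^{s-h_{j+1}}S(s-t)\,dW_t,\qquad D_j(s)=S(s)\big(2y_{s-h_j/2}-3y_{s-h_j}+y_{s-2h_j}\big).
$$
We use jointly measurable representatives in $(s,\omega,x)$. For fixed $s$, pointwise statements are meant for a.e. $x$.

The vector $\xi_j(s,x)$ is centered Gaussian and independent of $\mathcal F_{s-h_j}$. Its covariance is
$$
\Pi_j(x)=\sum_l\int_{h_{j+1}}^{h_j}(S(t)\phi_l)(x)^{\otimes2}\,dt ,
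$$
and $\Pi_j\ge c_0h_jI$ on $O$ by (H4). Since $\int\operatorname{tr}\Pi_j\,dm\le Ch_j$, the matrices $\Sigma_j=\sum_{i\ge j}\Pi_i$ are finite and tend to zero a.e.

For a measurable $b(s,x,z)\in\mathbb R^N$ with $|b|\le1_O$, let $b_j(s,x,\cdot)$ be the convolution of $b(s,x,\cdot)$ with $N(0,\Sigma_j(x))$. We usually omit $(s,x)$. Then
$$
b_j(z)=\mathbb E\,b_{j+1}(z+\xi_j),\qquad |\nabla^ib_j|\le Ch_j^{-i/2}1_O\quad(0\le i\le3). \tag{2.1}
$$
Put $\eta_j=1_O\min(1,h_j^{-1/2}|D_j|)$. Since $\|D_j(s)\|\le2Kh_j$,
$$
\|\eta_j(s)\|_2\le2Kh_j^{1/2}. \tag{2.2}
$$
By (2.1), for $0\le i\le2$,
$$
|\nabla^ib_{j+1}(z)-\nabla^ib_{j+1}(z')|\le Ch_j^{-i/2}\eta_j\qquad\text{if }|z-z'|\le|D_j|. \tag{2.3}
$$

**Lemma 2.1.** *For $y\in\mathcal L_K$ and $b$ as above,*
$$
\mathbb E\sup_{t\le T}\Big\|\int_0^tS(-s)\big[b(s,u_s)-b_n(s,\Theta_n(s))\big]ds\Big\|\le C2^{-n/6}.
$$

*Proof.* Fix $s\ge h_n$. We have $\mathbb E\|\Theta_j(s)-u_s\|^2\le Ch_j$, so $\Theta_j(s,x)\to u_s(x)$ almost surely for a.e. $x$. Fix such an $x\in O$.

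Let $g$ be a continuous map from $\mathbb R^N$ to its closed unit ball, and let $g_j=g*N(0,\Sigma_j(x))$. Then $g_j(\Theta_j)\to g(u_s)$. Telescoping and using (2.1) and (2.3) gives
$$
\big|\mathbb E[g(u_s)\mid\mathcal F_{s-h_n}]-g_n(\Theta_n)\big|\le C\,\mathbb E\Big[\sum_{j\ge n}\eta_j\,\Big|\,\mathcal F_{s-h_n}\Big].
$$
This inequality is preserved under pointwise limits of $g$. It therefore holds for all Borel maps into the unit ball, in particular for $g=b(s,x,\cdot)$.

Let $f_s$ be the integrand in the statement and $X_t=\int_0^tf_s\,ds$. The process $f$ is adapted and bounded in $H$, and (2.2) gives $\|\mathbb E[f_s\mid\mathcal F_{s-h_n}]\|\le Ch_n^{1/2}$. Expanding the square, we get $\mathbb E\|X_t\|^2\le Ch_n^{1/2}$.

The paths of $X$ are $C$-Lipschitz. A uniform grid with $M$ intervals thus gives
$$
\mathbb E\sup_t\|X_t\|\le C/M+CM^{1/2}h_n^{1/4}.
$$
Take $M=\lceil h_n^{-1/6}\rceil$. ∎

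### 2.2. A square function estimate

Define $G_s=\big(\sum_jh_j^{-2}|D_j(s)|^2\big)^{1/2}$.

**Lemma 2.2.** *For every $a<\infty$ there is a deterministic constant $C_a$ such that $\|G\|_{L^a(0,T;L^2)}\le C_a$ for all $y\in\mathcal L_K$.*

*Proof.* Let $\kappa=2\cdot1_{[1/2,1]}-1_{[1,2]}$ and $\kappa_h=h^{-1}\kappa(\cdot/h)$. For $s\in\mathbb R$,
$$
\gamma_j(s):=h_j^{-2}\|D_j(s)\|^2=\|(\kappa_{h_j}*\dot y)(s)\|^2 .
$$
Since $\int\kappa=0$, we have $|\hat\kappa(\omega)|\le C\min(|\omega|,|\omega|^{-1})$. Hence $\sum_j|\hat\kappa(h_j\omega)|^2\le C$.

Plancherel's theorem gives $\int_{\mathbb R}\sum_j\gamma_j\le CK^2T$. For any interval $J$, applying it to $\dot y\,1_{5J}$ gives
$$
\int_J\sum_{h_j\le|J|}\gamma_j\le CK^2|J|.
$$
Moreover $\gamma_j$ is $CK^2/h_j$-Lipschitz, so $\sum_{h_j>|J|}\gamma_j$ oscillates by at most $CK^2$ on $J$. Thus $\|G_s\|_2^2=\sum_j\gamma_j(s)$ is bounded in $L^1\cap\mathrm{BMO}$. The John–Nirenberg inequality concludes the proof. ∎

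### 2.3. Maximal regularity estimates

For $y\in\mathcal L_K$ put
$$
a_j=h_j^{1/2}|\nabla B_j(\Theta_j)|+h_j|\nabla^2B_j(\Theta_j)|,\qquad \mathcal E_s=\sum_{j:\,h_j\le s}(a_j^2+\eta_j).
$$
Each term of this sum is bounded by a constant. The sum itself is exponentially integrable.

**Lemma 2.3.** *There is $c_1>0$ such that $\mathbb E\int_Oe^{c_1\mathcal E_s}\,dm\le C$ for all $s\le T$ and $y\in\mathcal L_K$.*

*Proof.* Fix $s$, let $j$ range over the indices with $h_j\le s$, and put $\eta=\sum_j\eta_j$. Since $\eta_j\le1$, (2.2) gives, for integers $i\ge0$,
$$
m\{\eta>i+1\}\le m\Big\{\sum_{j\ge i}\eta_j>1\Big\}\le C2^{-i}.
$$
Hence, pathwise,
$$
\int_Oe^{\eta/2}\,dm\le C. \tag{2.4}
$$

Now fix $x\in O$ and write $\mathbb E_j=\mathbb E[\,\cdot\mid\mathcal F_{s-h_j}]$. Set
$$
M_j=B_{j+1}(\Theta_j+\xi_j)-B_j(\Theta_j),\qquad X_j=|B_{j+1}(\Theta_j+\xi_j)|^2-|B_j(\Theta_j)|^2 .
$$
Then $\mathbb E_jM_j=0$ and $\mathbb E_jX_j=\mathbb E_j|M_j|^2=:\nu_j$. Also $|X_j|\le\min(1,2|M_j|)$.

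Gaussian integration by parts identifies the coefficients of $M_j$ on the Hermite polynomials of degree one and two in $\Pi_j^{-1/2}\xi_j$. Bessel's inequality, summed over the components $B_j^i$ of $B_j$, gives
$$
\nu_j\ge\sum_{i=1}^N\Big(|\Pi_j^{1/2}\nabla B_j^i|^2+\tfrac12|\Pi_j^{1/2}\nabla^2B_j^i\,\Pi_j^{1/2}|^2\Big)(\Theta_j)\ge c\,a_j^2 .
$$

From $e^{-t}\le1-t+t^2$ for $|t|\le1$ we obtain $\mathbb E_je^{-X_j/8}\le1-\nu_j/16$. Therefore
$$
\exp\sum_{j\le n}\big(\nu_j/16-X_j/8\big)
$$
is a supermartingale in $n$, with mean at most one.

Since $\Theta_j+\xi_j=\Theta_{j+1}-D_j$, telescoping and (2.3) give $\sum_{j\le n}X_j\le1+C\eta$. Letting $n\to\infty$, we find
$$
\mathbb E\exp\Big(c\sum_ja_j^2-C\eta\Big)\le e^{1/8}.
$$
Integrate over $O$ and combine with (2.4) by Hölder's inequality. ∎

## 3. Linearized formulation of the equation

Let $y,y'\in\mathcal L_K$, with associated processes $u,u'$. Let $\sigma\le T$ be a stopping time such that
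$$
\|u_t\|_Y\le K,\qquad\|u'_t\|_Y\le K\qquad(t\le\sigma). \tag{3.1}
$$
We do not assume that $u$ and $u'$ solve (1.1). Define the residual
$$
\operatorname{res}(y,\sigma)=\mathbb E\sup_{t\le\sigma}\Big\|y_t-y_0-\int_0^tS(-s)\big[F(u_s)+B(s,u_s)\big]ds\Big\|,
$$
and put $\delta=\operatorname{res}(y,\sigma)+\operatorname{res}(y',\sigma)$ and $v=y-y'$.

For $\lambda\in[0,1]$, the process $y^\lambda=\lambda y+(1-\lambda)y'$ belongs to $\mathcal L_K$. A superscript $\lambda$ marks the objects of Section 2 built from it. From now on we write
$$
\mathcal E=\int_0^1\mathcal E^\lambda\,d\lambda,\qquad G=G^0+G^1 ,
$$
and note that $G^\lambda\le G$. Fix $n>j_*$ and define the matrix-valued potential
$$
V_s=\int_0^1\nabla B_n(s,\Theta_n^\lambda(s))\,d\lambda .
$$

**Lemma 3.1.** *For $t\le\sigma$,*
$$
v_t=v_0+\int_0^tS(-s)\big[V_sS(s)v_s+F(u_s)-F(u_s')\big]ds+e_t, \tag{3.2}
$$
*where $e$ is $C$-Lipschitz on $[0,\sigma]$ and $\mathbb E\sup_{t\le\sigma}\|e_t\|\le\delta+C2^{-n/6}$.*

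*Proof.* The predictor $\Theta_n^\lambda$ is affine in $\lambda$, so
$$
B_n(\Theta_n^1)-B_n(\Theta_n^0)=V_sS(s)(2v_{s-h_n}-v_{s-2h_n}).
$$
Since $|V|\le Ch_n^{-1/2}$, this differs from $V_sS(s)v_s$ by at most $Ch_n^{1/2}$ in $H$. In particular, the integrand in (3.2) is bounded in $H$ for $s\le\sigma$, so $e$ is $C$-Lipschitz. The bound on $e$ follows from Lemma 2.1, applied to $y$ and to $y'$. ∎

For $j<n$ and $s\ge h_j$ put
$$
V^j=\int_0^1\big[\nabla B_{j+1}(\Theta_j^\lambda+\xi_j)-\nabla B_j(\Theta^\lambda_j)\big]d\lambda,
$$
$$
Q^j=\int_0^1\big[\nabla B_{j+1}(\Theta_{j+1}^\lambda)-\nabla B_{j+1}(\Theta^\lambda_{j+1}-D_j^\lambda)\big]d\lambda .
$$
Set $V^j=Q^j=0$ for $s<h_j$, and let $Q=\sum_{j<n}|Q^j|$. All these functions vanish outside $O$.

**Lemma 3.2.** *The following hold.*

*(i) $|V^j|\le Ch_j^{-1/2}$, and $\mathbb E[V_s^j\mid\mathcal F_{s-h_j}]=0$ for $s\ge h_j$.*

*(ii) $\sum_{j<n}h_j|V^j|^2\le C(\mathcal E\wedge n)$ and $Q\le C(\mathcal E\wedge n)^{1/2}G$. In case (c), $\|Q_s\|_\rho\le C$.*

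*(iii) If $0\le t_0<s\le t_0+h_{j_*}$, then*
$$
\Big|V_s-\sum_{j<n,\ h_j\le s-t_0}V_s^j\Big|\le C(s-t_0)^{-1/2}+Q_s .
$$

*Proof.* Part (i) follows from (2.1).

For (ii), fix $\lambda$ and omit it. By (2.3) with $i=1$, the integrand of $V^j$ is bounded by
$$
Ch_j^{-1/2}(a_j+a_{j+1}+\eta_j).
$$
By the mean value theorem and (2.3) with $i=2$, the integrand of $Q^j$ is bounded by
$$
C(a_{j+1}+\eta_j)\,h_j^{-1}|D_j| .
$$
We have $\eta_j^2\le\eta_j\le1$ and $a_j\le C$, and there are at most $n$ indices. The first two bounds follow from the Cauchy–Schwarz and Jensen inequalities.

In case (c) we have $|\nabla^iB_j|\le Ch_j^{(\alpha-i)/2}$ for $i=1,2$. The integrand of $Q^j$ is then at most $Ch_j^{(\alpha-1)/2}\eta_j$. As $\rho\ge2$ and $\eta_j\le1$, (2.2) gives $\|\eta_j\|_\rho\le Ch_j^{1/\rho}$. The series over $j$ converges because
$$
\frac{\alpha-1}2+\frac1\rho=\frac{1+\alpha}2-\frac2r>0 .
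$$

For (iii), let $i\ge j_*$ be the least index with $h_i\le s-t_0$. Then $h_i\ge(s-t_0)/2$. If $i\le n$, telescoping gives
$$
V_s=\int_0^1\nabla B_i(\Theta_i^\lambda)\,d\lambda+\sum_{j=i}^{n-1}(V_s^j+Q_s^j),
$$
and (2.1) bounds the first term. If $i>n$, the sum in (iii) is empty and $|V_s|\le Ch_n^{-1/2}\le C(s-t_0)^{-1/2}$. ∎

Finally, for $R\ge1$ define the stopping time
$$
\tau=\sigma\wedge\inf\Big\{t:\int_0^t\!\!\int_Oe^{c_1\mathcal E_s}\,dm\,ds\ge R\Big\}.
$$
It does not depend on $n$. By Lemma 2.3 and Jensen's inequality,
$$
\mathbb P(\tau<\sigma)\le C/R. \tag{3.3}
$$

## 4. Proof of Theorem 1.4

In the setting of Section 3, put $\psi(t)=(\mathbb E\|v_{t\wedge\tau}\|^2)^{1/2}$. The following estimate is proved in Section 5.

**Lemma 4.1.** *There is $L\ge1$, and for each $R$ there is $n_0(R)$, with the following property. If $n\ge n_0(R)$ and $0\le t_0\le t_1\le T$ satisfy $t_1-t_0\le(Ln\log n)^{-1}$, then*
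$$
\psi(t_1)\le2\psi(t_0)+C\big(\delta^{1/2}+2^{-n/12}\big).
$$
*The numbers $L$, $n_0(R)$ and $C$ do not depend on $y$, $y'$ or $\sigma$.*

**Proposition 4.2.** *For all $K\ge1$ and $\varepsilon\in(0,1)$ there is $\delta_0>0$ with the following property. If $y,y'\in\mathcal L_K$ and $\sigma$ satisfy (3.1), and $\|v_0\|+\delta\le\delta_0$, then*
$$
\mathbb P\Big(\sup_{t\le\sigma}\|u_t-u_t'\|>\varepsilon\Big)\le\varepsilon .
$$

*Proof.* By (3.3), choose $R$ so that $\mathbb P(\tau<\sigma)\le\varepsilon/2$. Let $n$ be a large power of two, and suppose that $\psi(t_0)$ and $\delta^{1/2}$ are at most $2^{-n/12}$. Applying Lemma 4.1 at most $n/64$ times gives
$$
\psi(t)\le C2^{n/64-n/12}\le2^{-n/24}\qquad\text{for }t_0\le t\le T\wedge\Big(t_0+\frac1{64L\log n}\Big).
$$
At the end of this interval the assumption holds with $n/2$ in place of $n$.

We iterate with $n=2^{i_1},2^{i_1-1},\dots,2^{i_0}$. Since $\sum_i1/i=\infty$, for every large $i_0$ there is $i_1$ such that these intervals cover $[0,T]$. If $\delta_0\le2^{-2^{i_1}/6}$, we obtain
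$$
\sup_{t\le T}\psi(t)\le2^{-2^{i_0}/24}.
$$

The paths of $v_{\cdot\wedge\tau}$ are $2K$-Lipschitz. Chebyshev's inequality on a grid of mesh $\varepsilon/(4K)$ gives
$$
\mathbb P\Big(\sup_{t\le\tau}\|v_t\|>\varepsilon\Big)\le C\varepsilon^{-3}\sup_t\psi(t)^2 .
$$
This is at most $\varepsilon/2$ if $i_0$ is large. It remains to recall that $\|u_t-u'_t\|=\|v_t\|$. ∎

*Proof of Theorem 1.4.* For a continuous adapted $H$-valued process $u$ starting at $u_0$, and for $J>\|u_0\|_Y$, put
$$
y_t=S(-t)(u_t-Z_t),\qquad\sigma_J(u)=T\wedge\inf\{t:\|u_t\|_Y>J\}.
$$
The norm of $Y$ is lower semicontinuous on $H$. Hence $\sigma_J(u)$ is a stopping time, and $\|u_t\|_Y\le J$ on $[0,\sigma_J(u)]$.

If $u$ solves (1.1), with $B$ or with $B^{(k)}$, then $y$ stopped at $\sigma_J(u)$ belongs to $\mathcal L_K$ for some $K=K(J)\ge J$. The process associated with the stopped $y$ equals $u$ up to $\sigma_J(u)$. Below we apply the preceding results to these stopped processes.

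(i) For two solutions $u,u'$, take $\sigma=\sigma_J(u)\wedge\sigma_J(u')$. Then $v_0=0$ and $\delta=0$, so Proposition 4.2 gives $u=u'$ on $[0,\sigma]$. Let $J\to\infty$.

(ii) If $\mu=0$, the drift $F+B^{(k)}$ is Lipschitz on $H$ and has linear growth uniformly in $k$. The assumption on $u^k$ then follows from Picard iteration and Gronwall's lemma.

In general, apply Lemma 2.1 to $b=(B^{(k)}-B)/2$. Convolutions commute, so (2.1) gives $|b_n|\le C2^{n/2}/k$. For every stopping time $\sigma\le\sigma_J(u^k)$ we thus have
$$
\operatorname{res}(y^k,\sigma)\le C\inf_n\big(2^{-n/6}+2^{n/2}/k\big)\longrightarrow0\qquad(k\to\infty). \tag{4.1}
$$
Also $\sup_k\mathbb P(\sigma_J(u^k)<T)\to0$ as $J\to\infty$. By Proposition 4.2, $(u^k)$ is Cauchy in probability in $C([0,T];H)$. Its limit $u$ is adapted to the augmented filtration of $W$, and $\sup_t\|u_t\|_Y<\infty$ almost surely by Fatou's lemma.

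On bounded subsets of $Y$, the map $F$ is continuous from the norm topology of $H$ to the weak topology of $H$. Hence, for each $t$, the integral $\int_0^tS(-s)F(u_s^k)\,ds$ converges weakly, in probability, to $\int_0^tS(-s)F(u_s)\,ds$. The processes
$$
y_t^k-\int_0^tS(-s)F(u^k_s)\,ds
$$
are $m(O)^{1/2}$-Lipschitz, and so is their limit. It follows that $y$ stopped at $\sigma_J(u)$ also belongs to $\mathcal L_K$.

Take $\sigma=\sigma_J(u)\wedge\sigma_J(u^k)$. Lemma 2.1 and (2.1) give
$$
\mathbb E\sup_{t\le\sigma}\Big\|\int_0^tS(-s)\big[B(s,u_s^k)-B(s,u_s)\big]ds\Big\|\le C2^{-n/6}+C2^{n/2}\,\mathbb E\sup_{t\le\sigma}\|y^k_t-y_t\| .
$$
The last expectation tends to zero by bounded convergence. Let $k\to\infty$, then $n\to\infty$, then $J\to\infty$. Together with (4.1), this shows that $u$ solves (1.1). ∎

## 5. Main lemmata

Let $I=[t_0,t_1]$ have length $\ell\le1$. For an $H$-valued process $X$ on $I$, define the seminorm
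$$
[X]^2=\sup\sum_i\mathbb E\|X_{s_{i+1}}-X_{s_i}\|^2,
$$
where the supremum is over deterministic partitions of $I$. For a random function $f$ on $I\times E$, put
$$
\|f\|_{a,b}=\big(\mathbb E\|f\|^2_{L^a(I;L^b)}\big)^{1/2},\qquad(\mathcal If)_t=\int_{t_0}^tS(-s)f_s\,ds .
$$
Part (ii) of the next lemma is a mean square version of the transfer of Strichartz estimates to paths of finite variation of higher order; compare [17].

**Lemma 5.1.** *Let $X$ be continuous, and let $\mathcal N=(\mathbb E\|X_{t_0}\|^2)^{1/2}+[X]$. Let $f$ be bounded in $H$.*

*(i) For $0<h\le\ell$, $\ \mathbb E\int_{t_0+h}^{t_1}\|X_s-X_{s-h}\|^2ds\le h[X]^2$.*

*(ii) $\|S(\cdot)X\|_{p,r}\le C\ell^\theta\mathcal N$ and $\|X\|_{4,2}\le C\ell^{1/4}\mathcal N$.*

*(iii) $[\mathcal If]\le\|f\|_{1,2}$ and $[\mathcal If]\le C\ell^\theta\|f\|_{p',r'}$.*

*(iv) If $f$ is adapted, $f_s=0$ for $s<t_0+h$, and $\mathbb E[f_s\mid\mathcal F_{s-h}]=0$ for $s\ge t_0+h$, then $[\mathcal If]\le(2h)^{1/2}\|f\|_{2,2}$.*

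*Proof.* For (i), average the definition of $[X]$ over the shifts of a grid of mesh $h$.

For (ii), let $X^i$ be the step function equal to $X$ at the left endpoint of each dyadic subinterval of $I$ of length $2^{-i}\ell$. The values of $X^{i+1}-X^i$ are zero or increments of $X$ over disjoint dyadic intervals. Apply (H1) on each interval and use $\ell^2\subset\ell^p$. This gives
$$
\|S(\cdot)(X^{i+1}-X^i)\|_{p,r}\le C(2^{-i}\ell)^\theta[X].
$$
Sum over $i$, add the contribution of $X^0=X_{t_0}$, and use Fatou's lemma. The same argument with the $L^4(I;H)$ norm gives the second bound.

The first bound in (iii) is immediate. By duality, (H1) gives
$$
\Big\|\int_JS(-s)f_s\,ds\Big\|\le C|J|^\theta\|f\|_{L^{p'}(J;L^{r'})}
$$
for every interval $J\subset I$. Since $p'\le2$, we may sum the squares over a partition.

In (iv), $S(-s)f_s$ and $S(-s')f_{s'}$ are orthogonal in $L^2(\Omega;H)$ when $|s-s'|\ge h$. Hence
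$$
\mathbb E\Big\|\int_JS(-s)f_s\,ds\Big\|^2\le2h\int_J\mathbb E\|f_s\|^2ds,
$$
and we again sum over a partition. ∎

We return to the setting of Section 3 and collect the unbounded coefficients in one potential. Let $\Lambda=\Lambda_0\log n$, and put
$$
\Xi_s=|u_s|^\mu1_{\{|u_s|>1\}}+|u'_s|^\mu1_{\{|u'_s|>1\}},\qquad\Gamma_s=1_{\{s\le\tau\}}\big(Q_s+\Xi_s+n^21_{\{\mathcal E_s>\Lambda\}}\big).
$$

**Lemma 5.2.** *One can choose $\Lambda_0\ge1$, independently of $R$, and deterministic numbers $\varepsilon_n(R)\to0$, such that almost surely*
$$
\ell^{2\theta}\|\Gamma\|_{L^q(I;L^\rho)}\le\varepsilon_n(R)\qquad\text{whenever }I\subset[0,T]\text{ has length }\ell\le1/n .
$$

*Proof.* In all three cases $\mu\rho\le2\mu+2$. So (3.1) gives $\|\Xi_s\|_\rho\le C$ for $s\le\tau$.

Let $\mathcal B=\{(s,x):s\le\tau,\ \mathcal E_s(x)>\Lambda\}\subset[0,T]\times O$. By the definition of $\tau$, this set has measure at most $Rn^{-c_1\Lambda_0}$. Given finitely many pairs of finite exponents $a,b\ge1$, we can therefore choose $\Lambda_0$ so that
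$$
\|1_{\mathcal B}\|_{L^a(0,T;L^b)}\le CRn^{-2}. \tag{5.1}
$$
The pair $(q,\rho)$ controls the last term of $\Gamma$. It remains to estimate $Q$, for which we use Lemmas 2.2 and 3.2(ii).

In case (a) we have $\rho<2$. For $s\le\tau$,
$$
Q\le C\Lambda^{1/2}G1_O+Cn^{1/2}G1_{\mathcal B}.
$$
Use Hölder's inequality and (5.1) with $a=2q$ and $1/b=1/\rho-1/2$. The $L^q(I;L^\rho)$ norm of the right side is at most $C(\Lambda^{1/2}+R)$, and $n^{-2\theta}(\Lambda^{1/2}+R)\to0$.

In case (b) we have $\rho=2$ and $q\le2$. Then
$$
\ell^{2\theta}\|Q\|_{L^q(I;L^2)}\le Cn^{1/2}\ell^{\theta+1/q}\|G\|_{L^{1/\theta}(0,T;L^2)}\le Cn^{-\theta}.
$$

In case (c) we already know that $\|Q_s\|_\rho\le C$. ∎

*Proof of Lemma 4.1.* Let $I=[t_0,t_1]$ have length $0<\ell\le(Ln\log n)^{-1}$. Take $n$ so large that $\ell\le\min(h_{j_*},1/n)$ and $\varepsilon_n(R)\le1$. Put
$$
\bar v=v_{\cdot\wedge\tau},\qquad\mathcal N=\psi(t_0)+[\bar v],\qquad\varepsilon^2=n\Lambda\ell+\varepsilon_n(R).
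$$
The number $\mathcal N$ is finite because $\bar v$ is Lipschitz, and $\psi\le\mathcal N$ on $I$. Also $\ell\le\varepsilon^2\le\Lambda_0/L+\varepsilon_n(R)$.

We shall use the following consequences of Hölder's inequality, where $\mathcal P=L^q(I;L^\rho)$:
$$
\begin{aligned}
\|\Gamma f\|_{L^{p'}L^{r'}}&\le\|\Gamma\|_{\mathcal P}\|f\|_{L^pL^r},\\
\|\Gamma^{1/2}f\|_{L^2L^2}&\le\|\Gamma\|_{\mathcal P}^{1/2}\|f\|_{L^pL^r},\\
\|\Gamma^{1/2}f\|_{L^{p'}L^{r'}}&\le\|\Gamma\|_{\mathcal P}^{1/2}\|f\|_{L^2L^2}.
\end{aligned}\tag{5.2}
$$
We shall also use
$$
n(\mathcal E_s\wedge n)\le n\Lambda+\Gamma_s\qquad(s\le\tau). \tag{5.3}
$$

*Step 1 (Decomposition).* In the rest of the proof, $j$ ranges over the indices $j<n$ with $h_j\le\ell$. For $s\in I$ define
$$
w_s=1_{\{s\le\tau\}}S(s)\bar v_s,\qquad w_s^j=1_{\{t_0+h_j\le s\le\tau\}}S(s)(\bar v_s-\bar v_{s-h_j}),
$$
$$
\zeta^j_s=1_{\{t_0\le s-h_j\le\tau\}}V_s^jS(s)\bar v_{s-h_j},\qquad\chi_s^j=1_{\{s>\tau\}}\zeta_s^j .
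$$
For $s\ge t_0+h_j$ we have $V^jw=V^jw^j+\zeta^j-\chi^j$. By (3.2), Lemma 3.2(iii) and (H5),
$$
\bar v_t-\bar v_{t_0}=\mathcal I\Big(f+\sum_jV^jw^j+\sum_j\zeta^j-\sum_j\chi^j\Big)_t+e_{t\wedge\tau}-e_{t_0\wedge\tau},
$$
where $|f_s|\le C\big((s-t_0)^{-1/2}+\Gamma_s\big)|w_s|$. Lemma 5.1(i) and (ii) give
$$
\|w\|_{2,2}\le\ell^{1/2}\mathcal N,\qquad\|w\|_{p,r}\le C\ell^\theta\mathcal N,\qquad\|w^j\|_{2,2}\le h_j^{1/2}\mathcal N. \tag{5.4}
$$

*Step 2 (Potential terms).* Split $f$ into two parts, bounded by $C(s-t_0)^{-1/2}|w|$ and by $C\Gamma|w|$. Apply the two estimates of Lemma 5.1(iii) to these parts. With (5.2), (5.4) and Lemma 5.2, this yields
$$
[\mathcal If]\le C\big(\ell^{1/2}+\varepsilon_n(R)\big)\mathcal N\le C\varepsilon\mathcal N .
$$

Next let $U=\big(n^{-1}\sum_jh_j^{-1}|w^j|^2\big)^{1/2}$. By (5.4), $\|U\|_{2,2}\le\mathcal N$. The Cauchy–Schwarz inequality, Lemma 3.2(ii) and (5.3) give
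$$
\Big|\sum_jV^jw^j\Big|\le C\big((n\Lambda)^{1/2}+\Gamma^{1/2}\big)U .
$$
Splitting in the same way and using the third inequality of (5.2), we get
$$
\Big[\mathcal I\sum_jV^jw^j\Big]\le C\big((n\Lambda\ell)^{1/2}+\varepsilon_n(R)^{1/2}\big)\mathcal N\le C\varepsilon\mathcal N .
$$

*Step 3 (Terms created by stopping).* The function $\chi^j$ is supported in the time interval $(\tau,\tau+h_j]$, and $\|\chi_s^j\|\le Ch_j^{-1/2}\|\bar v_{s-h_j}\|$. By Hölder's inequality and Lemma 5.1(ii),
$$
[\mathcal I\chi^j]\le h_j^{1/2}\|\chi^j\|_{2,2}\le Ch_j^{1/4}\|\bar v\|_{4,2}\le C(h_j\ell)^{1/4}\mathcal N. \tag{5.5}
$$
The sum over $j$ is at most $C\ell^{1/2}\mathcal N$.

*Step 4 (Martingale terms).* The event $\{s-h_j\le\tau\}$ and the vector $\bar v_{s-h_j}$ are $\mathcal F_{s-h_j}$-measurable. By Lemma 3.2(i), we may apply Lemma 5.1(iv) to $\zeta^j$:
$$
\sum_j[\mathcal I\zeta^j]\le C\sum_jh_j^{1/2}\big(\|V^jw\|_{2,2}+\|V^jw^j\|_{2,2}+\|\chi^j\|_{2,2}\big).
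$$
The terms containing $\chi^j$ were bounded in (5.5). By Lemma 3.2(i) and (5.4), the middle terms sum to at most $C\sum_jh_j^{1/2}\mathcal N\le C\ell^{1/2}\mathcal N$.

For the first terms, use the Cauchy–Schwarz inequality in $j$, then Lemma 3.2(ii), (5.3) and the second inequality of (5.2):
$$
\sum_jh_j^{1/2}\|V^jw\|_{2,2}\le C\Big(\mathbb E\int_I\!\int_E(n\Lambda+\Gamma)|w|^2\,dm\,ds\Big)^{1/2}\le C\varepsilon\mathcal N .
$$

*Step 5 (Conclusion).* The process $e_{\cdot\wedge\tau}$ is $C$-Lipschitz. Hence Lemma 3.1 gives
$$
[e_{\cdot\wedge\tau}]^2\le C\,\mathbb E\sup_{t\le\sigma}\|e_t\|\le C(\delta+2^{-n/6}).
$$
Collecting the estimates, we obtain
$$
\mathcal N\le\psi(t_0)+C_*\varepsilon\mathcal N+C\big(\delta^{1/2}+2^{-n/12}\big),
$$
where $C_*$ does not depend on $L$, $R$ or $n$. Choose first $L$ and then $n_0(R)$ so that $C_*\varepsilon\le1/2$. Since $\psi(t_1)\le\mathcal N$, the lemma follows. ∎

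## 6. Applications

We now prove Theorem 1.5. Here $S(t)=e^{it\Delta}$, and the noise has the two modes $\phi_1=\phi$ and $\phi_2=i\phi$. Thus
$$
\sum_l\langle(S(t)\phi_l)(x),e\rangle^2=|(S(t)\phi)(x)|^2|e|^2 .
$$
In all cases $S(t)\phi\to\phi$ uniformly as $t\to0$, and $\inf_O|\phi|>0$. Here $O=\mathbb T$ in (i), and $O$ is a ball in (ii) and (iii). So (H4) holds.

### 6.1. Schrödinger equations on the circle

Hypothesis (H1) holds with $p=r=4$ and $\theta=1/8$. This is a short-time form of Bourgain's $L^4$ estimate [4], and we include the proof.

For a trigonometric polynomial $\varphi=\sum_n\varphi_ne^{inx}$,
$$
|S(t)\varphi|^2=\sum_kc_k(t)e^{ikx},\qquad c_k(t)=\sum_n\varphi_{n+k}\overline{\varphi_n}\,e^{-it(k^2+2nk)} .
$$
For $|k|\le h^{-1/2}$ we use $|c_k|\le\sum_n|\varphi_n|^2$. For larger $|k|$, the function $|c_k|$ has period $\pi/|k|$, and orthogonality over a period gives
$$
\int_0^h|c_k|^2dt\le(h+\pi h^{1/2})\sum_n|\varphi_{n+k}\varphi_n|^2 .
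$$
Summing over $k$, we get $\|S(\cdot)\varphi\|^4_{L^4((0,h)\times\mathbb T)}\le Ch^{1/2}\|\varphi\|^4$. Theorem 1.4, in case (b) with $\mu=0$, proves Theorem 1.5(i).

This covers the sublinear and saturated equations
$$
du=\big(i\partial_x^2u+c\,|u|^{\kappa-1}u\big)\,dt+\varepsilon\,d\beta,\qquad0\le\kappa<1,\ c\in\mathbb C,\ \varepsilon\ne0,
$$
with the nonlinearity set to zero at $u=0$. Indeed, $c|z|^{\kappa-1}z$ differs from the Lipschitz function $c\max(1,|z|)^{\kappa-1}z$ by a bounded Borel function.

### 6.2. Schrödinger equations on $\mathbb R^d$

We use the dispersive and Strichartz estimates [6, Chapter 2]. If $2<a<\infty$ and $\gamma(a):=d(\frac12-\frac1a)<1$, then
$$
\|S(t)\varphi\|_a\le C|t|^{-\gamma(a)}\|\varphi\|_{a'},\qquad\|S(\cdot)\varphi\|_{L^{2/\gamma(a)}(\mathbb R;L^a)}\le C\|\varphi\| . \tag{6.1}
$$
If $\gamma(r)<1$, Hölder's inequality in time gives (H1) for any $2<p<2/\gamma(r)$, with $\theta=1/p-\gamma(r)/2$.

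For $d\le3$ take $r=5$, which is case (a). For $d\ge4$ and $1-4/d<\alpha\le1$, take
$$
\frac4{1+\alpha}<r<\frac{2d}{d-2},
$$
which is case (c). This proves Theorem 1.5(ii) and (iii) for Lipschitz $F$.

### 6.3. Mass-subcritical power nonlinearities

Let $d\le3$, $F(z)=\pm i|z|^\mu z$ with $0<\mu<4/d$, and $u_0\in H^1$. It remains to verify the assumption of Theorem 1.4(ii).

Put $\nu=2\mu+2$ and $\gamma=\gamma(\nu)$. Then $H^1\subset Y$, $\gamma<1$, and $\gamma(\mu+1)=d\mu/2<2$. By Hölder's inequality,
$$
\|F(u)\|=\|u\|_\nu^{\mu+1},\qquad\|F(u)\|_{\nu'}\le\|u\|_\nu^\mu\|u\|,
$$
and $F$ is Lipschitz from bounded subsets of $Y$ to $H\cap L^{\nu'}$. The map $B^{(k)}$ is Lipschitz from $H$ to $H\cap L^{\nu'}$ and bounded uniformly in $k$. The process $S(t)u_0+Z_t$ is continuous in $H^1$.

By the first estimate in (6.1), pathwise contraction gives a maximal solution $u=u^k$. It is continuous in $Y$ and adapted to $W$. It extends to $[0,T]$ as soon as its $Y$ norm stays bounded. The following estimates are made on its interval of existence.

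We have $\langle F(u),u\rangle=0$. Itô's formula for $\|S(-t)u_t\|^2$, together with the Burkholder–Davis–Gundy and Gronwall inequalities, bounds $\mathbb E\sup_t\|u_t\|^2$ uniformly in $k$. Therefore
$$
\mathcal M=1+\|u_0\|_{H^1}+\sup_t\|Z_t\|_{H^1}+\sup_t\|u_t\|
$$
is bounded in probability, uniformly in $k$.

Let $X(t)=\|u_t\|_\nu$. On a compact interval $J$, restart the equation for $u-Z$ at the left endpoint. The second estimate in (6.1) gives
$$
\|X\|_{L^{2/\gamma}(J)}\le C\mathcal M+C\int_JX^{\mu+1}ds\le C\mathcal M+C|J|^{1-d\mu/4}\|X\|_{L^{2/\gamma}(J)}^{\mu+1}.
$$
A continuity argument on intervals whose length depends only on $\mathcal M$ bounds the $L^{2/\gamma}$ norm of $X$ by some $C(\mathcal M)$.

Finally, the first estimate in (6.1) gives
$$
X(t)\le C\mathcal M+C\mathcal M\int_0^t(t-s)^{-\gamma}X(s)^\mu\,ds .
$$
Choose $\kappa\in[0,1)$ with $\kappa\le\mu$ and $\gamma+\gamma(\mu-\kappa)/2<1$. If $\mu<1$, take $\kappa=\mu$. Otherwise take $\kappa$ close to $1$, which works because $\gamma(\mu+1)<2$. With $X^*(t)=\sup_{s\le t}X(s)$, Hölder's inequality yields
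$$
X^*(t)\le C(\mathcal M)\big(1+X^*(t)^\kappa\big).
$$
So $X^*$ is bounded in terms of $\mathcal M$. Hence $u^k$ is global and $\sup_t\|u_t^k\|_Y$ is bounded in probability. This completes the proof of Theorem 1.5. ∎
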